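# Symplectic double covers of almost complex manifolds, and the fundamental groups of symplectically aspherical manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N$ be a closed almost complex manifold of dimension $2n\ge 6$, and let $a\in H^2(N;\mathbb Z)$ satisfy $a^n>0$. We prove that a branched double cover of $N$ carries a symplectic form representing the pullback of $a$. The covering map is $n$-connected. Together with a four-dimensional variant, this determines the fundamental groups of closed symplectically aspherical manifolds: for $n\geq 2$, a finitely presented group $\Gamma$ occurs in dimension $2n$ if and only if $a^n\neq0$ for some $a\in H^2(\Gamma;\mathbb R)$.

## 1. Introduction

A symplectic form is *aspherical* if its class vanishes on $\pi_2$. Ibáñez, Kędra, Rudyak and Tralle [IKRT] asked which groups are fundamental groups of closed symplectically aspherical manifolds, and in which dimensions; see also [KRT2, Question 6.1].

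To answer this, one must construct closed symplectic manifolds whose symplectic class is pulled back from a prescribed space. This is a weak form of the existence problem for symplectic structures, which is open in dimensions $2n\geq6$: is every closed almost complex manifold with a class satisfying $a^n>0$ symplectic [El, Conjecture 6.1]? We show that the answer is yes after a branched double cover.

A map is *$n$-connected* if it is bijective on $\pi_i$ for $i<n$ and surjective on $\pi_n$.

**Theorem A.** *Let $N$ be a closed connected almost complex manifold of dimension $2n\ge6$, and let $a\in H^2(N;\mathbb Z)$ satisfy $\langle a^n,[N]\rangle>0$. There is a double cover $\pi:M\to N$, branched along a smooth submanifold dual to a positive multiple of $a$, such that $\pi^*a$ is represented by a symplectic form. The map $\pi$ is $n$-connected.*

We prove this together with a version of Donaldson's hypersurface theorem that needs no symplectic form on $N$. An *almost symplectic form* is a nondegenerate 2-form inducing the given orientation. Up to homotopy, such a form is the same as an almost complex structure.

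Let $\eta$ be almost symplectic. A *symplectic divisor* for $(N,\eta,a)$ is a closed oriented submanifold $D$, dual to a positive multiple of $a$, with the following property: after a homotopy of $\eta$, the restriction $\eta|_D$ is symplectic, induces the orientation of $D$, and represents a positive multiple of $a|_D$.

**Theorem B.** *Let $(N,\eta)$ be a closed connected almost symplectic manifold of dimension $2n\geq 6$, and let $a\in H^2(N;\mathbb Z)$ satisfy $\langle a^n,[N]\rangle>0$. Then $(N,\eta,a)$ has a symplectic divisor. Moreover, $N\setminus\{\mathrm{pt}\}$ has a symplectic form in the class $a$, homotopic to $\eta$, whose end is the negative symplectization of a contact sphere.*

The remaining results include dimension four.

**Theorem C.** *Let $T$ be a finite connected complex and $n\ge2$. Let $a\in H^2(T;\mathbb Q)$ and $z\in H_{2n}(T;\mathbb Q)$ satisfy $\langle a^n,z\rangle>0$. Then there are a closed symplectic manifold $(M^{2n},\omega)$ and an $n$-connected map $f:M\to T$ such that $[\omega]=f^*a$ and $f_*[M]$ is a positive multiple of $z$.*

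For example, let $T$ be any closed cohomologically symplectic $2n$-manifold. By Poincaré duality, $f$ is then an isomorphism on rational cohomology in every degree except possibly $n$.

**Theorem D.** *Let $\Gamma$ be a finitely presented group and $n\ge 2$. The following are equivalent.*

1. *$\Gamma$ is the fundamental group of a closed symplectically aspherical $2n$-manifold $M$.*
2. *There is $a\in H^2(\Gamma;\mathbb R)$ with $a^n\ne0$.*

*When these hold, one can arrange $\pi_2(M)\neq0$. If $n\geq3$, one can arrange $\pi_2(M)=0$ exactly when $\Gamma$ has a classifying space with finite 3-skeleton.*

Thus the symplectically aspherical groups are exactly the orientable surface groups of positive genus and the finitely presented groups having a real degree-two class of nonzero square. Theorem D also determines the invariant $\nu(\Gamma)$ and the classes $\mathcal B_{2n}$ ($n\ge2$) and $\mathcal A_{2n}$ ($n\ge3$) of [IKRT].

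We do not prove that $N$ itself is symplectic. In particular, the form in Theorem A is not claimed to be invariant under the deck transformation.

### Previous results

Gompf realized every finitely presented group by a closed symplectic manifold, without asphericity [G1]. He also constructed symplectically aspherical manifolds with $\pi_2\ne0$ [G2]. The implication (1)⇒(2) of Theorem D is known [IKRT]. Its converse was known for special families, and the abelian symplectically aspherical groups were classified in [KRT1]. See [DDJ] for recent Kähler examples.

Fine and Panov [FP] proved that every closed oriented even-dimensional manifold receives a map of positive degree from a symplectic manifold. Their theorem does not control the symplectic class, the degree or the fundamental group.

Eliashberg and Murphy [EM2] obtained forms with one conical singularity on connected sums $N\#S$. Here $S$ is already symplectic, and the class is $a+C[\omega_S]$ with $C$ large. Theorem B removes the summand $S$. Symplectic divisors also appear as a hypothesis in announced work of Gironella, Presas and Toussaint on $N\times T^2$, which we do not use.

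### The idea

Given a symplectic divisor, [EM2] makes $N$ symplectic outside a small domain with overtwisted boundary. A suitable embedded Lagrangian disc would enlarge this domain to a ball with standard contact boundary, which could then be filled symplectically. The h-principle supplies only an immersed disc.

We construct a Donaldson hypersurface that avoids both the domain and the disc, so that the two branches at each double point lift to different sheets of the branched double cover. The cover is then symplectic. Higher cyclic covers are symplectic too, and they serve as divisors in the next dimension. This gives an induction.

## 2. Tools

Homotopies of almost symplectic forms are through nondegenerate forms. Such a homotopy extends from a closed subcomplex to the whole manifold. It also extends from a submanifold on which the form is nondegenerate, by splitting off the orthogonal complement.

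We glue along contactomorphic convex and concave boundaries by rescaling one piece and inserting part of a symplectization. We suppress these adjustments, which affect neither diffeomorphism types nor homotopy classes of forms.

We use the following results.

**(T1) Cobordisms** [EM2, Theorem 1.1]. Let $W^{2n}$, $n\ge2$, be a connected almost symplectic cobordism between nonempty contact manifolds. Suppose a component of its negative boundary is overtwisted. If $n=2$, suppose the same for its positive boundary. Then the form is homotopic, relative to the boundary up to a conformal factor, to a Liouville cobordism structure between these contact manifolds.

**(T2) Lagrangian immersions** (Gromov–Lees; see [Gr] and [EMi, Chapter 16]). Let $\iota:D^n\to(E,d\lambda)$ be a Lagrangian immersion with $\iota^*\lambda=0$ near $\partial D^n$, and an arbitrary map elsewhere. Suppose its differential near the boundary extends to a Lagrangian bundle monomorphism over $\iota$. Then $\iota$ is homotopic, relative to a neighbourhood of the boundary, to a Lagrangian immersion.

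**(T3) Quantitative transversality** [Do, Au; Mo, §1]. Let $L$ be a Hermitian line bundle of curvature $-i\omega$ on an almost Kähler manifold $(X,\omega,J,g)$, not necessarily compact. Measure derivatives of sections of $L^m$ in the metric $mg$. A sequence of sections is *asymptotically holomorphic* if
$$|\sigma|+|\nabla\sigma|+|\nabla^2\sigma|=O(1),\qquad |\bar\partial\sigma|+|\nabla\bar\partial\sigma|=O(m^{-1/2}).$$
Let $S$ be a compact submanifold and $\varepsilon>0$. For large $m$, such a sequence has an asymptotically holomorphic perturbation, of $C^1$-size at most $\varepsilon$, that is *uniformly transverse along $S$*. This means that for some $c>0$ independent of $m$, the map $\nabla\sigma|_{TS}$ has a right inverse of norm at most $1/c$ at every point of $S$ where $|\sigma|<c$.

Here $S$ may be a compact domain: apply the statement in $X\times\mathbb C$ to a closed submanifold containing $S\times\{0\}$ as a domain.

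**(T4) Loose spheres.** In contact dimension at least five, every Legendrian sphere is formally Legendrian isotopic to a loose one [Mu]. Contact $(+1)$-surgery on a loose sphere is overtwisted [CMP, Theorem 1.1].

**(T5) Flexible embeddings** [CE, Theorem 13.1; EM1, Theorem 6.2]. Let $P^{2n}$, $n\geq3$, be a compact handlebody with handles of index at most $n$, and let $\omega$ be an exact symplectic form on $P$. Then the identity is isotopic, through embeddings $P\to P$, to an embedding whose image is a Weinstein domain for $\omega$. See also [Yo] for the underlying h-principle in dimension six.

### Neighbourhoods of divisors

Let $D\subset N$ be dual to $c_1(L)$, with a symplectic form $\omega_D$ representing $2\pi c_1(L)|_D$. Identify a tubular neighbourhood $U$ of $D$ with $\{|z|\le 1/2\}\subset L|_D$. Choose a connection of curvature $-i\omega_D$, with angular form $\vartheta$, so that $d\vartheta=-\omega_D$. Put
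$$\lambda=-(1-|z|^2)\vartheta. \tag{2.1}$$
Then $d\lambda$ extends to a symplectic form on $U$ with concave boundary. A defining section of $D$, equal to $z$ on $U$, gives a unitary trivialization of $L$ over $N\setminus D$. In this trivialization, the connection $d-i\lambda$ extends smoothly over $D$.

### Cyclic covers

Let $p:A\to N^{2n}$ be a Hermitian line bundle over a compact manifold, with $n\geq2$. Let $s$ be a transverse section of $A^l$ whose zero set $H$ lies in the interior. For $d\geq2$ dividing $l$, put
$$N(s,d)=\{t\in A^{l/d}:t^d=s\}.$$
The projection $\pi:N(s,d)\to N$ is a $d$-fold cover ramified along $R=\{t=0\}$.

**Lemma 2.1.** *Let $\eta$ be almost symplectic on $N$. Suppose $\eta|_H$ is nondegenerate and induces the orientation of $H$ as a zero set. If a 2-form $\gamma$ is positive on $\ker d\pi$ along $R$, then $\pi^*\eta+\varepsilon\gamma$ is nondegenerate for small $\varepsilon>0$. Its homotopy class is independent of $\gamma$.*

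*Proof.* This is the usual argument [Gr, G2]. The form $(\pi^*\eta)^n$ is nonnegative and vanishes only on $R$. Along $R$ we have $(\pi^*\eta)^{n-1}\wedge\gamma>0$. Expanding the top power in $\varepsilon$ proves nondegeneracy. The admissible forms $\gamma$ form a convex set, which gives the last statement. ∎

We can take $\gamma=d\beta$, where $\beta$ is $\operatorname{Im}(\bar t\,\nabla t)$ cut off near $R$. We call the resulting form the *lift* of $\eta$. It is closed wherever $\pi^*\eta$ is.

When $d=l$, we can instead take the fibrewise area form $v$ of $A$, extended using a connection. Hence:

$$N(s,l)\subset(A,\ p^*\eta+\varepsilon v)\text{ is almost symplectic, with form homotopic to the lift.}\tag{2.2}$$

**Lemma 2.2.** *Suppose $N$ is closed and connected, and the complement of a tubular neighbourhood $\nu H$ has a handle decomposition with indices at most $n$. Then $\pi$ is $n$-connected.*

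*Proof.* Dually, $N$ is obtained from $\nu H$ by attaching handles of index at least $n$. Their lifts build $N(s,d)$ from $\nu R$. Let $N_1$ be the union of $\nu H$ and the $n$-handles. Let $M_1$ be the union of $\nu R$ and one lift of each $n$-handle.

Since $\nu R\to\nu H$ is a homotopy equivalence, so is $M_1\to N_1$. The inclusion $M_1\subset N(s,d)$ is $(n-1)$-connected, and $N_1\subset N$ is $n$-connected. The claim follows. ∎

## 3. Separating Lagrangian discs in a double cover

A *cap* consists of:

- a compact connected symplectic manifold $(X^{2n},\omega)$ with nonempty boundary, where $n\geq2$;
- a Hermitian line bundle $L$ with a connection of curvature $-i\omega$;
- a unitary trivialization of $L$ over an open set $E\supset\partial X$, in which $\nabla=d-i\lambda$.

We require $\lambda=e^r\alpha$ on a collar $[0,3]\times\partial X\subset E$, where $\alpha$ is a contact form and $\partial X=\{r=0\}$. Thus the boundary is concave. The length of the collar is no restriction, since we can attach part of a symplectization.

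A *disc system* is a Lagrangian immersion $\iota:\Delta\to E$ of a finite disjoint union of $n$-discs, whose part in the collar is the embedded cylinder over the Legendrian link $\iota(\partial\Delta)\subset\partial X$.

**Proposition 3.1.** *Let $\Delta=\Delta^+\sqcup\Delta^-$ be a disc system in a cap, possibly empty. After a small perturbation of $\iota$ outside the collar, there are $k>0$ and a transverse section $s$ of $L^{2k}$ with the following properties.*

1. *$\operatorname{Re}s>0$ on $\partial X$, and $H=s^{-1}(0)$ is a closed symplectic submanifold, positively oriented as a zero set.*
2. *$X\setminus\nu H$ is obtained from a collar of $\partial X$ by attaching handles of index at most $n$.*
3. *$\iota$ avoids $H$ and lifts to an embedding of $\Delta$ in $\{t\in L^k:t^2=s\}$. The lift of $\partial\Delta^\pm$ lies in the copy $\{\pm\operatorname{Re}t>0\}$ of $\partial X$.*

*Proof.* Choose a compatible $J$ that is cylindrical on the collar: it preserves $\xi=\ker\alpha$ and sends $\partial_r$ to the Reeb field. Extend all data cylindrically a little beyond $\partial X$. Constants below are independent of $m$.

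**Step 1: choosing the degree.** Perturb $\iota$ so that its only self-intersections are transverse double points $\iota(p_j)=\iota(q_j)$. Let $h:\Delta\to\mathbb R$ be the primitive of $\iota^*\lambda$ that vanishes in the collar. Put
$$\theta_j=h(p_j)-h(q_j).$$

These numbers can be varied independently. In a Weinstein neighbourhood of the branch through $p_j$, replace that branch by the graph of $\delta\,d\rho$, where $\rho$ is a bump function equal to 1 near $p_j$. For small $\delta$ this creates no double points, changes $\theta_j$ by $\pm\delta$, and fixes the other $\theta_i$. We may therefore assume that $2\pi$ and the $\theta_j$ are linearly independent over $\mathbb Q$.

Set $\epsilon_j=1$ if $p_j,q_j$ both lie in $\Delta^+$ or both lie in $\Delta^-$, and $\epsilon_j=-1$ otherwise. By Kronecker's theorem, there are arbitrarily large $k$ with
$$|\arg(-\epsilon_je^{ik\theta_j})|<\pi/8\quad\text{for all }j. \tag{3.1}$$
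Take such $k$ and put $m=2k$. Then $|\arg e^{im\theta_j}|<\pi/4$.

**Step 2: a section that does not vanish on the discs.** We adapt the construction of [AGM]. On a small normal disc bundle of $\Delta$, the exponential map is a local diffeomorphism. Pull all data back by it, and extend $h$ to a function $\hat h$ by integrating $\lambda$ along normal rays.

Write a normal vector as $\sum y_iJe_i$, where $(e_i)$ is a local orthonormal frame of $\Delta$ with dual frame $(e^i)$. The homotopy formula for radial contraction gives
$$\lambda-d\hat h=-\sum y_ie^i+O(|y|^2). \tag{3.2}$$
Hence $\hat\sigma=\exp(im\hat h-m|y|^2/2)$ satisfies
$$\nabla\hat\sigma=im\Big(\sum y_i(e^i+i\,dy_i)+O(|y|^2)\Big)\hat\sigma .$$
The forms $e^i+i\,dy_i$ have type $(1,0)$ along $\Delta$. Also $|y|^be^{-m|y|^2/2}=O(m^{-b/2})$ for each $b\geq0$. It follows that $\hat\sigma$ is asymptotically holomorphic.

Cut $\hat\sigma$ off at a small fixed radius, and push it forward to $X$ by summing over preimages. The result $\sigma_0$ is asymptotically holomorphic. We claim that
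$$\operatorname{Re}\big(e^{-imh}\,\sigma_0\circ\iota\big)\ge c_0>0\quad\text{on }\Delta. \tag{3.3}$$

At $x\in\Delta$, the preimage $(x,0)$ contributes 1. There is at most one other preimage $(x',y')$, and it occurs only when $x$ is near some $p_j$ or $q_j$. By transversality, $|y'|$ is comparable to the distance from $x$ to that point. Integrating (3.2) along the branch containing $x$ gives
$$\hat h(x',y')-h(x)=\pm\theta_j+O(|y'|^2).$$
Put $\tau=m|y'|^2/2$. The second contribution has modulus at most $e^{-\tau}$ and argument $\pm m\theta_j+O(\tau)$. So for some fixed $\tau_0>0$, its real part is nonnegative when $\tau\le\tau_0$, and at least $-e^{-\tau_0}$ otherwise. This proves (3.3).

Apply (T3) to $X$. Then apply it to $\{r=1\}$, with a perturbation small enough to preserve the first transversality estimate. If both perturbations are small, the resulting section $\sigma$ satisfies (3.3) with $c_0/2$ in place of $c_0$. Moreover, for some $0<c<1$,
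$$|\sigma|+|\nabla\sigma|\ge c\ \text{ on }X,\qquad |\sigma|+\big|\nabla\sigma|_\xi\big|\ge c\ \text{ on }\{r=1\}. \tag{3.4}$$
To obtain the second inequality from (T3), compose $\nabla\sigma$ with a unit real covector that annihilates its value on the Reeb field.

**Step 3: keeping the zeros away from the boundary.** On the collar put
$$u=\exp\big(-m(e^r-e)\big).$$
Then
$$\nabla u=-me^r(dr+i\alpha)\,u.$$
Thus $\bar\partial u=0$ and $\nabla u|_\xi=0$. In the metric $mg$, we have $|\nabla u|\ge c_1\sqrt m\,|u|$. Cut $u$ off in $2\le r\le3$, where it and its derivatives are exponentially small, and set $s=u+\sigma$. We claim that for large $m$,
$$|\bar\partial s|+|\nabla\bar\partial s|=O(m^{-1/2}),\qquad |s|+|\nabla s|\ge c/4. \tag{3.5}$$

The first estimate is immediate. For the second, there are three cases.

- If $|u|\ge c/4$, then $|\nabla s|\ge c_1c\sqrt m/4-O(1)$.
- Suppose $|u|<c/4$ and $r\le1+m^{-3/4}$. Then $r>1$, so the point is at distance $O(m^{-1/4})$ from $\{r=1\}$ in the metric $mg$. By (3.4) and the $C^2$ bound on $\sigma$, we have $|\sigma|+|\nabla\sigma|_\xi|\ge c/2$. Since $\nabla u|_\xi=0$, the estimate follows.
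- Everywhere else, $u$ and $\nabla u$ tend uniformly to zero, and (3.4) applies.

By (3.5), $|\bar\partial s|<|\partial s|$ along $H$. So $H$ is a transverse, positively oriented symplectic zero set. On $\partial X$, the positive function $u$ dominates $\sigma$. This proves (1).

**Step 4: handles.** We follow Donaldson's Lefschetz argument. Put $\psi=-\log|s|$ and $\gamma=\nabla s/s$ on $X\setminus H$. Then $d\psi=-\operatorname{Re}\gamma$ and $d\gamma=-im\omega$, so
$$-d(d\psi\circ J)=m\omega+2\operatorname{Im}d(\gamma^{0,1}).$$

At a critical point of $\psi$, the form $\gamma$ is imaginary, and therefore $|\partial s|=|\bar\partial s|$. By (3.5), $|\nabla s|=O(m^{-1/2})$ and $|s|\ge c/8$ there. Thus $d(\gamma^{0,1})=O(m^{-1/2})$ at that point, and
$$\operatorname{Hess}\psi(w,w)+\operatorname{Hess}\psi(Jw,Jw)>0\qquad(w\ne0).$$
Every real subspace of dimension greater than $n$ contains a complex line. So a small Morse perturbation of $\psi$ has only critical points of index at most $n$. Finally, $\partial_r\psi>0$ on $\partial X$, and $\psi\to+\infty$ at $H$ with no critical points near $H$. This proves (2).

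**Step 5: lifting.** Since $h=0$ wherever $u\circ\iota\neq0$, the function $w=e^{-2ikh}s\circ\iota$ has positive real part on $\Delta$. Using the principal square root, define a lift of $\iota$ by
$$t=\pm e^{ikh}\sqrt w\quad\text{on }\Delta^\pm .$$
At a double point,
$$\frac{t(p_j)}{t(q_j)}=\epsilon_je^{ik\theta_j}\,\frac{\sqrt{w(p_j)}}{\sqrt{w(q_j)}} .$$
The left side is $\pm1$. The last fraction has argument in $(-\pi/2,\pi/2)$, so (3.1) excludes $+1$. The lift is therefore injective, and it has the required boundary. ∎

## 4. From a divisor to a symplectic cover

In this section $n\ge3$. We first construct a local model.

**Lemma 4.1.** *The closed ball $B^{2n}$ has a decomposition $B=Z\cup_YW$ and an almost symplectic form $\eta_B$ with the following properties.*

1. *$Z\cong S^{n-1}\times D^{n+1}$ lies in the interior of $B$.*
2. *$(W,\eta_B)$ is a Weinstein cobordism from an overtwisted $Y=\partial Z$ to the standard sphere $\partial B$. It has one handle, of index $n$. Denote its core, extended down to $Y$, by $\Delta_0$.*
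3. *Every neighbourhood of $Z\cup\Delta_0$ contains a ball $B'\supset Z$ such that $\eta_B$ is homotopic to a symplectic form by a homotopy supported in $B'$.*

*Proof.* The standard Legendrian unknot bounds a flat Lagrangian disc in $(B,\omega_{\rm st})$. By (T4), the unknot is formally isotopic to a loose sphere $\Lambda$. Insert the trace of the formal isotopy in a collar. This gives a smoothly unknotted disc $G$ bounded by $\Lambda$, cylindrical near its boundary. Its differential is homotopic, through monomorphisms and relative to the boundary, to a Lagrangian monomorphism.

Cover this homotopy by automorphisms of $TB$. Pulling back deforms $\omega_{\rm st}$, relative to a neighbourhood of $\partial B$, to a form $\eta_B$ for which $G$ is Lagrangian. After a further deformation, $\eta_B$ is the standard form of $T^*G$ near $G$.

A suitable neighbourhood $W$ of $\partial B\cup G$ is now the elementary Weinstein cobordism with cocore $G$. Its negative boundary $Y$ is the contact $(+1)$-surgery on $\Lambda$, which is overtwisted by (T4). Since $G$ is unknotted, the complement $Z$ is $S^{n-1}\times D^{n+1}$.

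For (3), take a thin neighbourhood $B'$ of $Z\cup\Delta_0$ whose boundary is transverse to the Liouville field. The Liouville flow identifies $B\setminus\operatorname{int}B'$ with the region between $\partial B$ and a star-shaped hypersurface in the standard ball. By uniqueness of collars, $\omega_{\rm st}$ is isotopic relative to $\partial B$ to a symplectic form that equals $\eta_B$ on a neighbourhood of this region. The two forms are homotopic relative to $\partial B$, and hence relative to this collar. ∎

From now on, $A$ denotes a line bundle with $c_1(A)=a$.

**Lemma 4.2.** *Suppose $(N,\eta,a)$ has a symplectic divisor $D$ dual to $ba$, where $N$ is closed and connected. Embed $B$ in $N\setminus D$. Then $\eta$ is homotopic to a form $\eta'$ with the following properties.*

- *Near $Z$, it is a constant multiple of $\eta_B$.*
- *It makes $X=N\setminus\operatorname{int}Z$ a cap, with $L=A^b$ and $E=X\setminus D$. The trivialization of $L$ extends over $Z$.*
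- *There is a Lagrangian immersion $\Delta_0\to E$ equal to the inclusion near $\partial\Delta_0$.*

*Proof.* Deform $\eta$ so that it is given by (2.1) on a neighbourhood $U$ of $D$, and equals $\eta_B$ on $B$. Apply (T1) to the cobordism $N\setminus\operatorname{int}(Z\cup U)$ from $Y$ to $\partial U$. Gluing back $U$ and $Z$ gives $\eta'$.

The Liouville form extends (2.1) over $X\setminus D$, so $d-i\lambda$ is the required connection. The homotopy in (T1) turns the differential of $\Delta_0\subset W$ into a Lagrangian monomorphism for $\eta'$, unchanged near the boundary. Now apply (T2). ∎

**Proposition 4.3.** *In the situation of Lemma 4.2, there are an even $l>0$ and a transverse section $s$ of $A^l$ whose zero set satisfies the hypothesis of Lemma 2.1 for $\eta'$, and such that for every even $d$ dividing $l$:*

- *the lift of $\eta'$ to $N(s,d)$ is homotopic to a symplectic form representing $\pi^*a$;*
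- *$\pi:N(s,d)\to N$ is $n$-connected.*

*Proof.* Let $\Delta^+$ be the immersed disc of Lemma 4.2. Let $\Delta^-$ be its image under a small Hamiltonian isotopy that equals the Reeb flow on the collar. Their boundaries are disjoint, so they form a disc system.

Apply Proposition 3.1, and extend $s$ over $Z$ with positive real part. Put $l=2kb$. Since $Z$ has handles of index $0$ and $n-1$, Lemma 2.2 shows that $\pi$ is $n$-connected.

In $N(s,2)$ there are two copies of $Z$, each with an embedded Lagrangian disc attached. These two configurations are disjoint and contractible, and they miss the ramification locus. The map
$$N(s,d)\to N(s,2),\qquad t\mapsto t^{d/2},$$
is a covering away from that locus. So the configurations lift to $d$ disjoint configurations in $N(s,d)$, one for each copy of $Z$.

Choose the lift of $\eta'$ to equal $\pi^*\eta'$ near these configurations. It is symplectic outside the copies of $Z$. By the Lagrangian neighbourhood theorem, relative to the collar of $Y$, each configuration has a neighbourhood isomorphic to a neighbourhood of $Z\cup\Delta_0$ in the rescaled model. For the lifts of $\Delta^-$, first extend the Reeb isotopy over $Z$. This changes the form on $Z$ only by a homotopy relative to the boundary.

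By Lemma 4.1(3), a homotopy supported in $d$ disjoint balls makes the lifted form symplectic everywhere. Outside these balls its class is $2\pi b\,\pi^*a$. Removing balls does not change $H^2$, so this is its class on all of $N(s,d)$. Rescale. ∎

Taking $d=2$, Theorem A follows once symplectic divisors are known to exist.

## 5. Dimension four

In dimension four we need a different model, which changes the topology.

Let $Y$ be the overtwisted 3-sphere supported by the open book with annular page and monodromy one negative Dehn twist. Attach Weinstein handles along two copies $\Lambda_1,\Lambda_2$ of the core circle, lying on different pages. The monodromy becomes one positive twist. We obtain a Weinstein cobordism $W$ from $Y$ to the standard sphere.

The page framing of the core is $+1$, so the handles are attached along a zero-framed Hopf link. Thus $W$ is a twice-punctured $S^2\times S^2$. The involution $(q,p)\mapsto(-q,-p)$ of the page induces a coorientation-preserving contactomorphism that reverses each $\Lambda_i$. Hence the rotation numbers vanish, and $c_1(W)=0$.

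Almost complex structures inducing a spin$^c$ structure $\mathfrak s$ are given by nowhere-zero positive spinors. On a closed 4-manifold, the indices of the zeros of a positive spinor sum to
$$\tfrac14\big(c_1(\mathfrak s)^2-2\chi-3\operatorname{sign}\big). \tag{5.1}$$
The index determines the homotopy class of the structure near a small sphere around the zero.

For $S^4$, the number (5.1) is $-1$. Replace a standard ball in $S^4$ by $B^4\cup_YW$. This gives $S^2\times S^2$ with $c_1=0$, for which the number is $-2$. So the structure near $Y=\partial B^4$ has index $-1$.

**Proposition 5.1.** *Let $V$ be a closed connected oriented 4-manifold with a spin$^c$ structure $\mathfrak s$ and a class $a=c_1(A)$. Suppose a positive multiple of $a$ is dual to a connected surface $C$ with*
$$C\cdot C>0,\qquad \langle c_1(\mathfrak s),[C]\rangle=\chi(C)+C\cdot C. \tag{5.2}$$
*Let $V'=V\#r(S^2\times S^2)$ with $r$ large. Extend $a$ and $\mathfrak s$ so that $a$ and $c_1(\mathfrak s)$ vanish on the new summands.*

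*Then the complement $X$ of finitely many balls in $V'$ has a symplectic form $\omega$ that induces $\mathfrak s$ and represents a positive multiple of $a$. There are also an even $l$ and a transverse section $s$ of $A^l$, with positively oriented symplectic zero set in $X$, such that for every even $d$ dividing $l$:*

1. *$\pi:M=V'(s,d)\to V'$ is 2-connected.*
2. *$M$ contains disjoint punctured copies $Q_i$ of $S^2\times S^2$, on each of which $\pi$ is null-homotopic.*
3. *$M_0=M\setminus\bigcup\operatorname{int}Q_i$ lies over $X$. The lift of $\omega$ to $M_0$ extends to a symplectic form on the closed manifold $M'$ obtained by replacing each $Q_i$ with a ball.*

*Proof.* Give a neighbourhood $U$ of $C$ the concave structure (2.1). Attaching handles to $Y\#\partial U$ along $\Lambda_1,\Lambda_2$ gives a Weinstein cobordism to $\partial U$. Glue it to $U$. The result $U'\cong U\#(S^2\times S^2)$ has overtwisted concave boundary and embeds in $V'$.

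By (5.2) and $c_1(W)=0$, its first Chern class is $c_1(\mathfrak s)|_{U'}$. Since $H^2(U';\mathbb Z)$ is torsion-free, its spin$^c$ structure is $\mathfrak s|_{U'}$.

Each summand $S^2\times S^2$ lowers (5.1) by one. For large $r$, the spinor on $U'$ therefore extends over $V'$ with a nonempty finite set of zeros, all of index $-1$. Remove balls around these zeros to obtain $X$.

Then $X\setminus\operatorname{int}U'$ is an almost symplectic cobordism from copies of $Y$ to $Y\#\partial U$. Both ends are overtwisted, so (T1) applies. As in Lemma 4.2, $X$ becomes a cap, with $L$ a power of $A$ trivialized over $V'\setminus C$.

Since $c_1(W)=0$, the Lagrangian framing along each $\Lambda_i$ extends over a disc in a collar of $Y$. By (T2), each copy of $\Lambda_i$ in $\partial X$ bounds an immersed Lagrangian disc in a collar. Lengthen the collar at its negative end. Let $\Delta^+$ be the union of these discs, and let $\Delta^-$ be a pushoff as in Proposition 4.3.

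Apply Proposition 3.1, and extend $s$ over the removed balls with positive real part. Lemma 2.2 gives (1).

Each lifted ball in the double cover now has two Lagrangian discs attached. These configurations are embedded, disjoint and simply connected, so they lift to $M$. Their thin neighbourhoods are copies $Q_i$ of $B^4\cup_YW$. Each $Q_i$ projects into a ball in $V'$, which proves (2). Finally, the boundary of $M_0$ consists of concave standard contact spheres. Filling them with star-shaped balls proves (3). ∎

## 6. Existence of symplectic divisors

Let $(N,\eta,a)$ be as in Theorem B. We construct a divisor by induction on $n$.

### 6.1. The case $n=3$

We have $SO(6)/U(3)=\mathbb{CP}^3$ and $\mathrm{Spin}^c(6)/U(3)=S^7$. Consequently, on an oriented rank-six bundle over a complex of dimension at most six, homotopy classes of almost symplectic structures correspond to spin$^c$ structures. In particular, two of them differ by a class in $H^2(\,\cdot\,;\mathbb Z)$.

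**Step 1: a hypersurface satisfying (5.2).** Put $\mu=\langle a^3,[N]\rangle>0$. For large even $b$, we first find a transverse section of $A\oplus A^b$ whose zero set $C$ is connected and satisfies
$$\chi(C)=\big\langle (c_1(N)-(b+1)a)\,ba^2,[N]\big\rangle. \tag{6.1}$$
The right side is even and equals $-\mu b^2+O(b)$.

Start with a transverse section $(z_1,z_2)$ of $A\oplus A$. By tubing, make its zero set $C_0$ connected. Choose a section $\tau$ of $A^b|_{C_0}$ with exactly $b\mu$ simple zeros, all in one disc $\delta\subset C_0$. Extend $\tau$ to a tubular neighbourhood and cut it off.

For small $\varepsilon$, the zero set $C$ of $(z_1,z_2^b-\varepsilon\tau)$ is a connected $b$-fold branched cover of $C_0$, with
$$\chi(C)=b\chi(C_0)-b(b-1)\mu=-\mu b^2+O(b).$$
Its part over $\delta$ lies in a 6-ball and has genus $\mu b^2/2+O(b)$.

In this ball, $C$ is a framed surface. By the Pontryagin–Thom construction, a framed surgery in the ball is realized by changing the section there. Such a surgery can raise the genus by one. It can also lower the genus by one when the genus is at least two, because Pontryagin's quadratic form then vanishes on some nonseparating curve. Only $O(b)$ such changes are needed, so we can achieve (6.1).

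Perturb the two components of the section, away from $C$, to be separately transverse. Let $V$ be the zero set of the first. Make $V$ connected using tubes that avoid the zero set of the second. Then $V$ is dual to $a$, and $C\subset V$ is dual to $ba|_V$.

The splitting $TN|_V=TV\oplus A$ gives $V$ a spin$^c$ structure $\mathfrak s$ with $c_1(\mathfrak s)=c_1(N)-a$. We have $C\cdot C=b^2\mu>0$, and (6.1) is the equality in (5.2).

**Step 2: a divisor after stabilization.** The manifold $V'$ of Proposition 5.1 also embeds in $N$ dual to $a$, by ambient connected sums with small copies of $S^2\times S^2$. Apply that proposition with $d=l$.

The cover $M$ lies in the normal bundle $A|_{V'}$. It therefore embeds in $N$, dual to $la$. Over $X$, the forms $\eta$ and $p^*\omega+\varepsilon v$ induce the same spin$^c$ structure. By (2.2), after a homotopy of $\eta$ we may assume that $\eta|_{M_0}$ is the symplectic form of Proposition 5.1(3).

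Let $S_i=S^2\times\{\mathrm{pt}\}\subset Q_i$. These spheres are null-homotopic in $N$, so $A$ is trivial over them. Perform surgery on the pair $(N,M)$ along each $S_i$, replacing
$$(S^2\times D^4,\ S^2\times D^2)\quad\text{by}\quad(D^3\times S^3,\ D^3\times S^1).$$
This turns each $Q_i$ into a ball. The result is a pair $(N',M')$, where $M'$ is the symplectic manifold of Proposition 5.1.

By general position, the $S_i$ form a trivial link in a ball $B_0\subset N$. Since $\pi_2(SO(4))=0$, their framings are standard. Therefore
$$N'=(N\setminus\operatorname{int}B_0)\cup P,$$
where $P$ is a punctured connected sum of copies of $S^3\times S^3$. Both $a$ and the spin$^c$ structure of $\eta$ extend from $N\setminus\operatorname{int}B_0$ to $N'$. Denote the resulting class and almost symplectic form by $a'$ and $\eta'$.

We check that $M'$ is a symplectic divisor for $(N',\eta',a')$. Let $N_0$ be the common complement of the surgery regions.

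- The restriction $H^2(N_0)\to H^2(N\setminus B_0)$ is an isomorphism. So on $N_0$ we have $a'=a$, and $\eta'$ is homotopic to $\eta$.
- The restriction $H^2(N')\to H^2(N_0)$ is injective, and $M'\cap N_0=M\cap N_0$. So $M'$ is dual to $la'$.
- The restriction $H^2(M')\to H^2(M_0)$ is injective, with integer or real coefficients. So the symplectic class of $M'$ is a positive multiple of $a'|_{M'}$. For the same reason, $\eta'$ on $TN'|_{M'}$ is homotopic to the sum of the symplectic form and a normal area form.

**Step 3: removing the stabilization.** Apply Lemma 4.2 to $N'$, choosing $B$ disjoint from $P$. We obtain a cap $N'\setminus\operatorname{int}Z$ containing $P$.

Its form is exact on $P$, since $H^2(P)=0$, and $P$ has only handles of index 0 and 3. By (T5), after an isotopy $P$ is a Weinstein subdomain. Remove its interior. The new boundary is a concave contact 5-sphere. Since this sphere is simply connected, the connection near it is gauge equivalent to $d-i\lambda$, where $\lambda$ is the Liouville form of $P$.

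By isotopy extension, we have made
$$X_1=N\setminus\operatorname{int}(Z\sqcup B_0)$$
a cap. Its line bundle is a power of $A$, and its symplectic form is homotopic to $\eta|_{X_1}$. This homotopy extends over $N$.

Proposition 3.1, with no discs, gives a closed symplectic hypersurface $H\subset X_1$. Since $H^2(N;\mathbb Z)\to H^2(X_1;\mathbb Z)$ is injective, $H$ is dual in $N$ to a positive multiple of $a$. It is the required divisor.

### 6.2. The inductive step

Let $n\ge4$. Choose a connected submanifold $V^{2n-2}\subset N$ dual to $a$. Its normal bundle is $A|_V$. We first arrange that $V$ is almost symplectic.

For dimension reasons, there is a complex monomorphism $A|_V\to TN|_V$. Compare it with the real monomorphism given by the normal bundle. Both are sections of a bundle whose fibre has the homotopy type of the Stiefel manifold $V_2(\mathbb R^{2n})$. This fibre is $(2n-3)$-connected, with $\pi_{2n-2}=\mathbb Z$. So the only obstruction to a homotopy between the sections is an integer $o$.

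Over a generator of $\pi_{2n-2}$, the quotient bundle is $TS^{2n-2}$, whose Euler number is 2. Comparing the Euler numbers of the two quotient bundles gives
$$\pm2o=\chi(V)-\big\langle c_{n-1}(TN-A)\,a,[N]\big\rangle .$$
Ambient connected sum with a small $S^1\times S^{2n-3}$ lowers $\chi(V)$ by 2. Ambient connected sum with a small $S^2\times S^{2n-4}$ raises it by 2. We can therefore arrange $o=0$.

After a homotopy, we then have $\eta=p^*\eta_V+\varepsilon v$ on a tubular neighbourhood of $V$, for some almost symplectic form $\eta_V$ on $V$. Moreover,
$$\langle a^{n-1},[V]\rangle=\langle a^n,[N]\rangle>0.$$
By induction, $(V,\eta_V,a|_V)$ has a symplectic divisor. Apply Proposition 4.3 to $V$ with $d=l$.

The symplectic manifold $V(s,l)$ lies in $A|_V$, and hence in $N$. It is homologous to $l[V]$, and its symplectic class is the restriction of $a$. By (2.2) and the homotopy statement in Proposition 4.3, its symplectic form is the restriction of a form homotopic to $\eta$. Thus it is a symplectic divisor for $(N,\eta,a)$. This completes the induction.

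### 6.3. Proof of Theorems A and B

We have constructed the divisor. Proposition 4.3 with $d=2$ now proves Theorem A.

For the last assertion of Theorem B, remove from $N$ the neighbourhood (2.1) of the divisor and a disjoint ball. By [BEM], the boundary of the ball has an overtwisted contact structure in the induced almost contact class. Apply (T1), glue back the neighbourhood of the divisor, attach a negative symplectization, and rescale. ∎

## 7. Realization and fundamental groups

**Proof of Theorem C.** After scaling, we may assume that $a=c_1(A)$ is integral. Rational framed bordism equals rational homology. So a positive multiple of $z$ is represented by a map $g:N\to T$ from a closed stably parallelizable manifold. By framed surgery below the middle dimension [Wa, Theorem 1.2], we may assume that $g$ is $n$-connected. Pull $A$ and $a$ back to $N$.

*Suppose $n\ge3$.* The virtual complex bundle
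$$\zeta_j=\mathbb C^n+j(\bar A-A)$$
is stably trivial as a real bundle. Its total Chern class is $((1-a)/(1+a))^j$. Thus $c_n(\zeta_j)=(-1)^nb_ja^n$, where the integers $b_j$ are even and tend to $+\infty$.

The number $\chi(N)$ is even, because $w_{2n}(N)=0$. For large $j$, we can therefore choose $r\ge0$ such that $N_1=N\#r(S^n\times S^n)$ satisfies
$$\chi(N_1)=\chi(N)+2(-1)^nr=\langle c_n(\zeta_j),[N]\rangle .$$
The pullback of $\zeta_j$ to $N_1$ is represented by a complex bundle of rank $n$. This bundle is stably isomorphic to $TN_1$ as a real bundle, and has the same Euler number. It is therefore isomorphic to $TN_1$ as an oriented real bundle, so $N_1$ is almost complex.

Apply Theorem A to $N_1$. Composing the cover with the $n$-connected map $N_1\to N\to T$ gives $f$.

*Suppose $n=2$.* Choose a connected surface $C\subset N$ dual to $a$. Since $N$ is spin, $C\cdot C$ is even, and there is a spin$^c$ structure with $c_1=-2ja$ for every $j$. For large $j$, add handles to $C$ until
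$$\chi(C)=-(2j+1)\,C\cdot C.$$
Then (5.2) holds. Apply Proposition 5.1 with $V=N$ and $d=2$.

The composite $M\to V'\to N\to T$ is 2-connected and is null-homotopic on each $Q_i$. Up to homotopy, it therefore factors through the collapse $M\to M'$. This collapse has degree one and is an isomorphism on $\pi_1$. The resulting map $f:M'\to T$ is 2-connected, and $f_*[M']=2g_*[N]$.

On $M_0$, the symplectic class is a positive multiple of $f^*a$. The same then holds on $M'$. Rescale. ∎

**Proof of Theorem D.** Suppose (1) holds. A degree-two real class that vanishes on $\pi_2(M)$ is pulled back from $B\Gamma$. So $[\omega]$ is the pullback of some $a\in H^2(\Gamma;\mathbb R)$. Since $[\omega]^n\ne0$, we have $a^n\neq0$.

Suppose (2) holds. Choose $z\in H_{2n}(\Gamma;\mathbb Z)$ with $\langle a^n,z\rangle>0$. Since $H_2(\Gamma;\mathbb Z)$ is finitely generated, we can perturb $a$ to a rational class while keeping this inequality.

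Choose a model of $B\Gamma$ with finite 2-skeleton. Let $T$ be a finite subcomplex that contains the 2-skeleton and carries $z$. Theorem C gives a closed symplectic $2n$-manifold $M$ with $\pi_1(M)=\Gamma$, whose symplectic class is pulled back from $B\Gamma$. This class vanishes on $\pi_2(M)$, which proves (1).

To obtain $\pi_2(M)\ne0$, use $T\vee S^2$, with $a$ extended by zero. The map $f$ is surjective on $\pi_2$.

Now let $n\ge3$. If $B\Gamma$ has a model with finite 3-skeleton, choose $T$ to contain that skeleton. Then $\pi_2(M)=\pi_2(T)=0$. Conversely, if a closed manifold $M$ has $\pi_2(M)=0$, attaching cells of dimension at least four to $M$ produces a classifying space for $\pi_1(M)$ with finite 3-skeleton. ∎
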